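# A POLYNOMIAL-TIME TRIMMING METHOD FOR LIST-DECODABLE ESTIMATION BEYOND THE NORMAL MODEL

Claude

*Autonomous unpublished manuscript*

Suppose that an adversary has replaced all but a fraction $\alpha$ of a sample from an unknown law on $\mathbb R^d$. For every fixed $\alpha$, we compute in polynomial time at most $\lfloor 1/\alpha\rfloor$ estimates of mean and covariance, one of which is correct up to dimension-free errors in the spectral, relative Frobenius and Mahalanobis senses. The covariance matrix is arbitrary and may be singular. The law must be anti-concentrated and satisfy a weak Poincaré inequality. This admits all affine images of uniform distributions on $\ell_p$-balls and of anti-concentrated product laws with exponential tails. Beyond rotational symmetry, the best previous running time was quasi-polynomial. Polynomial-time list-decodable regression, subspace recovery and robust clustering follow.

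**1. Introduction.** If the regular observations make up only a fraction $\alpha\le 1/2$ of the data, the outliers may imitate other populations, and no single estimate can be right. One may still ask for a short *list* of estimates that contains a good one [Charikar, Steinhardt and Valiant (2017)].

This paper deals with list-decoding a covariance matrix of which nothing is known in advance. The difficulty lies in its *small* eigenvalues: the regular observations may lie near a hyperplane that the data set as a whole does not reveal. Finding that hyperplane includes list-decodable linear regression. A short list requires *anti-concentration*, which means that the regular law itself gives little mass to thin slabs.

The known efficient methods need a sum-of-squares *certificate* of anti-concentration. Such certificates were introduced for regression by Karmalkar, Klivans and Kothari (2019) and Raghavendra and Yau (2020). They were later used for clustering [Bakshi et al. (2020)], subspace recovery [Bakshi and Kothari (2021)] and covariance estimation [Ivkov and Kothari (2022)]. These certificates have polynomial size, but they apply to affine images of the normal and certain other spherically symmetric laws.

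Bakshi et al. (2024) went beyond this symmetry. They treated anti-concentrated bounded product laws and $\ell_p$-balls, in *quasi-polynomial* time. The spectral method of Diakonikolas et al. (2023) needs no certificate, but its guarantee permits an estimate that is arbitrarily too large in a few directions. To our knowledge, polynomial time has remained an open problem even for the uniform distribution on an unknown parallelotope. We solve it for a class that contains the examples just named. The list may even be given the smallest possible length, $\lfloor1/\alpha\rfloor$.

Our method has some features in common with the trimmed determinant criterion of Gallegos and Ritter (2005). They trim and partition in one procedure, judge the retained points by the determinant of their scatter matrix, and iterate a reduction step in the Mahalanobis metric of those points. Their breakdown analysis rests on the overlap of a retained cluster with the original data. In our setting, call a set *irreducible* if no trimming to a fixed fraction lowers its determinant, suitably normalized, by more than a constant factor. Two irreducible sets that overlap have comparable covariance matrices. So it suffices to iterate reduction steps until an irreducible set is reached, without losing the regular observations.

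The main new tool, Theorem 3.1, allows us to recognize irreducibility. It shows that the normal of a heavy thin slab lies close to a subspace of bounded dimension which can be sampled from the cumulant tensors. Several ingredients come from elsewhere. Our reduction step is a variant of the multifilter of Diakonikolas, Kane and Stewart (2018). Random contraction of tensors is taken from Ma, Shi and Steurer (2016) and Schramm and Steurer (2017). Moment tensors and Appell polynomials of Poincaré laws were exploited by Kothari and Steinhardt (2017) and Liu and Li (2022). The failure of Stein's identity was used to find nonnormal directions by Blanchard et al. (2006).

In Section 2 we state the model and the main theorem. Section 3 treats the detection of thin slabs, Section 4 the algorithm and Section 5 the applications.

1.1. *General notation and preliminaries.* A probability $P$ on $\mathbb R^d$ has mean $\mu_P$, covariance matrix $\Sigma_P$ and moment matrix
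$$S_P=E_P\,(1,x^T)^T(1,x^T),\qquad \det S_P=\det\Sigma_P .$$
*Standard coordinates* of $P$ are affine coordinates on the affine hull of its support in which $\mu_P=0$ and $\Sigma_P=\mathbf I$. We write $\|\cdot\|_F$ for the Euclidean norm of a tensor and $\|\cdot\|$ for the spectral norm.

For a tensor $T$ of order $m$, put $|T|_\Sigma^2=\langle T,\Sigma^{\otimes m}T\rangle$. For a polynomial $p$ and $\rho\ge1$, define
$$\mathcal E_{P,\rho}(p)=\sum_{m\ge1}\rho^m E_P|\nabla^mp|^2_{\Sigma_P}.$$
In standard coordinates, these norms are Euclidean.

We call $P'$ *$K$-close* to $P$, $K\ge1$, if $K^{-1}S_P\le S_{P'}\le KS_P$ and if $\|S_{P'}-\mathbf I\|_F\le K$ in standard coordinates of $P$. Then the two laws have the same affine hull and, in these coordinates,
$$K^{-1}\mathbf I\le\Sigma_{P'}\le K\mathbf I,\qquad \|\Sigma_{P'}-\mathbf I\|_F\le2K,\qquad|\mu_{P'}|^2\le K. \tag{1}$$
Closeness is symmetric with $K^2$ in place of $K$, and transitive with $2K^2$ in place of $K$.

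Running times count operations on real numbers, including spectral decompositions and normal variates. Constants never depend on $d$ or $n$.

**2. The model and the main result.** We need two properties of a law, both invariant under affine maps.

DEFINITION 2.1. (a) $P$ is *$(\rho,t)$-regular* if $\operatorname{Var}_Pp\le\mathcal E_{P,\rho}(p)$ for all polynomials $p$ of degree at most $t$. It is *$\rho$-regular* if this holds for all $t$.

(b) $P$ is *$(\delta,\theta)$-spread* if, in standard coordinates, $P(|u^Tx-b|\le\delta)\le\theta$ for all unit vectors $u$ and all $b\in\mathbb R$.

(c) Let $\psi$ be nondecreasing with $\psi(0+)=0$. The class $\mathcal D(\rho,\psi)$ consists of the $\rho$-regular laws that are $(\delta,\psi(\delta))$-spread for all $\delta>0$.

EXAMPLE 2.1. (a) A law whose standardized version satisfies the Poincaré inequality $\operatorname{Var}f\le\rho E|\nabla f|^2$ is $\rho$-regular. Log-concave laws are spread with $\psi(\delta)=2\delta$ [Lovász and Vempala (2007), Lemma 5.5]. Hence, one class $\mathcal D(\rho,\psi)$ contains all normal laws and all affine images of uniform distributions on $\ell_p$-balls, $1\le p\le\infty$. For their Poincaré constants, see Sodin (2008) and Latała and Wojtaszczyk (2008).

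(b) Let $Z$ have independent standardized coordinates with $Ee^{|Z_i|/b}\le2$ and $\sup_yP(|Z_i-y|\le\delta)\le\psi_0(\delta)$. Then $Z$ is $64b^2$-regular by Lemma A.4. It is spread with $\psi$ a universal multiple of $\psi_0$ [Rudelson and Vershynin (2015), Corollary 1.4]. Its support need not be connected.

2.1. *The replacement model.* A clean sample of $n$ independent observations is drawn from a law $D$. An adversary inspects it and replaces at most $(1-\alpha)n$ of its points arbitrarily. We observe the result $x_1,\dots,x_n$. Let $C$ be the empirical measure of the clean sample and $J$ the set of unchanged indices, so that $\#J\ge\alpha n$. The model in which outliers are merely added is a special case.

THEOREM 2.1 (List-decoding in polynomial time). *Fix $\alpha\in(0,1]$, an integer $g$ with $(g+1)\alpha>1$, $\rho$, $\psi$ and $\xi>0$. There are constants $c$, $K$ and a randomized algorithm with the following property. For all $d$, all $D\in\mathcal D(\rho,\psi)$ on $\mathbb R^d$ and all $n\ge(2d)^c$, it returns in $n^c$ operations at most $g$ probabilities on the data. With probability at least $1-\xi$, one of them is $K$-close to $D$.*

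*If $g=\lfloor2/\alpha\rfloor$ and $\psi(\delta)\le A\delta$, then $K$ is bounded by a polynomial in $\rho$, $A$ and $1/\alpha$.*

The choice $g=\lfloor1/\alpha\rfloor$ is admissible. For small $\xi$ it cannot be lowered, since the data may consist of that many remote samples. If $\alpha>1/2$, we obtain a single estimate.

2.2. *Trimming and the determinant.* The trimmed versions of $P$ are the probabilities $Q\le P/\varepsilon$. Refitting the normal model to $Q$ raises the mean log-likelihood under $Q$ by half of
$$L(Q|P)=\operatorname{tr}(S_P^{-1}S_Q)-(d+1)-\log\frac{\det\Sigma_Q}{\det\Sigma_P}=\sum_i(\lambda_i-1-\log\lambda_i),$$
where the $\lambda_i$ are the eigenvalues of $S_P^{-1}S_Q$. (For singular $\Sigma_P$, work in the affine hull.) This is the gain from re-estimation in the reduction step of Gallegos and Ritter [(2005), proof of Theorem 3.1]. Irreducibility means that it is bounded for all trimmed versions.

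PROPOSITION 2.1 (Irreducibility). *Let $P$ be $(\rho,2)$-regular and $(\delta,\theta)$-spread, $\delta\le1$, $\theta\le1/2$. Every probability $Q\le P/(2\theta)$ is $K$-close to $P$ with $K=8\rho/(\theta\delta^2)$. In particular, $L(Q|P)\le K^3$.*

PROOF. Use standard coordinates of $P$. Clearly, $S_Q\le\mathbf I/(2\theta)$. For symmetric $B$, regularity gives
$$\operatorname{Var}_P(x^TBx)\le8\rho^2\|B\|_F^2. \tag{2}$$
Since $(E_Qf-E_Pf)^2\le\operatorname{Var}_Pf/(2\theta)$ for every $f$, it follows that $\|S_Q-\mathbf I\|_F^2\le(8\rho^2+2)/(2\theta)\le K^2$.

Now let $v_0^2+|v|^2=1$. If $|v|^2\ge\theta/4$, then $Q$ gives mass at least $1/2$ to the set $|v_0+v^Tx|>\delta|v|$, so $E_Q(v_0+v^Tx)^2\ge\theta\delta^2/8$. Otherwise, the $L^2(Q)$-norm of $v_0+v^Tx$ is at least $|v_0|-|v|/\sqrt{2\theta}\ge1/2$. Thus, $S_Q\ge K^{-1}\mathbf I$. The last claim follows from $\lambda-1-\log\lambda\le(\lambda-1)^2/\lambda$. □

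Regularity of a finite weighted set can be checked by an eigenvalue computation. The next section shows how to check that a regular set is spread.

**3. Detecting thin slabs.** In this section, $P$ is a probability on $n$ points of $\mathbb R^d$, in standard coordinates.

THEOREM 3.1. *Given $\rho\ge1$ and $\delta,\theta\in(0,1)$, put $\delta_1=\delta\theta^{3/2}/24$. There are constants $t\ge2$, $c$ and a randomized search with $(2dn)^c$ operations that has the following property. If $P$ is $(\rho,t)$-regular but not $(\delta_1,\theta)$-spread, then the search finds, with probability at least $1/2$, a unit vector $v$ and a number $b$ such that*
$$P(|v^Tx-b|\le\delta)\ge\theta/2. \tag{3}$$

We need some notation and a lemma. Let $\Lambda(z)=\log E_Pe^{z^Tx}$. The cumulant tensors and Appell tensors of $P$ are
$$\kappa_j=\nabla^j\Lambda(0),\qquad A_m(x)=\nabla_z^m\,e^{z^Tx-\Lambda(z)}\big|_{z=0}.$$
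For a tensor $T$ of order $j-1$, let $M_j(T)=\kappa_{j+1}(T,\cdot,\cdot)$, a symmetric $d\times d$ matrix.

Given a unit vector $u$, put $Y=u^Tx$. Then $\langle u^{\otimes m},A_m(x)\rangle=a_m(Y)$ for a polynomial $a_m$ of degree $m$. We have $a_0=1$, $a_m'=ma_{m-1}$ and $Ea_m(Y)=0$ for $m\ge1$. Differentiating the identity $E[xe^{z^Tx-\Lambda(z)}]=\nabla\Lambda(z)$ gives
$$\kappa_{j+1}(v,T)=E[(v^Tx)\langle T,A_j(x)\rangle]. \tag{4}$$
In particular, the vectors $h_j=\kappa_{j+1}(\cdot,u^{\otimes j})=E[x\,a_j(Y)]$ satisfy
$$h_0=0,\qquad h_1=u,\qquad h_j=M_j(u^{\otimes(j-1)})\,u\quad(j\ge2).$$

LEMMA 3.1. *Let $P$ be $(\rho,t)$-regular, $t\ge2$. There are constants $\sigma$, $F$, depending only on $\rho$ and $t$, such that for all unit vectors $u$:*

(a) $\|\kappa_{j+1}(u,\cdot)\|_F\le\sigma$ *for* $1\le j\le t$;

(b) $\|M_j(u^{\otimes(j-1)})\|_F\le F$ *for* $2\le j\le t$.

PROOF. Part (a), with $\sigma=t!(2\rho)^{t/2}$, follows from (4), the Cauchy–Schwarz inequality and Lemma A.1(b).

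For (b), differentiate
$$E[xx^Te^{sY-\Lambda(su)}]=\nabla^2\Lambda(su)+\nabla\Lambda(su)\nabla\Lambda(su)^T$$
$j-1$ times at $s=0$. This gives
$$E[xx^Ta_{j-1}(Y)]=M_j(u^{\otimes(j-1)})+\sum_{l=0}^{j-1}\binom{j-1}{l}h_lh_{j-1-l}^T .$$
Since $a_{j-1}(Y)$ is centered and has $L^2$-norm at most $\sigma$, (2) bounds the Frobenius norm of the left side by $\sqrt8\rho\sigma$. By (a), that of the sum is at most $2^t\sigma^2$. □

PROOF OF THEOREM 3.1. Put $H=8/(\delta\sqrt\theta)$, so that $\delta_1=\theta/(3H)$. Take $t$ from Lemma A.2 for $\rho,\theta,H$. One *trial* of the search uses a constant $k$, chosen below, and has two steps.

(i) For $j=2,\dots,t$, draw a tensor $G_j$ of order $j-1$ with independent standard normal entries. Let $W_j$ be spanned by the eigenvectors of $M_j(G_j)$ for the $\min(k,d)$ eigenvalues of largest modulus. Put $W=W_2+\dots+W_t$.

(ii) For each $v$ in a $(1/H)$-net of the unit sphere of $W$, decide by sorting whether (3) holds for some $b$.

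The net has bounded size, so a trial takes polynomial time. Fix a unit vector $u$ and a number $b$ with $P(|Y-b|\le\delta_1)>\theta$.

($\alpha$) *There is a constant $\tau>0$ such that the trial succeeds if $\operatorname{dist}(h_j,W)\le\tau$ for $2\le j\le t$.*

By Lemmas A.1(a) and A.2, there is a polynomial $f$ of degree at most $t$, with coefficients bounded by $t$, such that $Ef(Y)^2\le1$ and $Ef'(Y)\ge H$. The properties of the $a_j$ imply
$$f=\sum_{j=0}^tc_ja_j,\qquad c_j=Ef^{(j)}(Y)/j!.$$
Here $c_1\ge H$, and all $|c_j|$ are bounded by a constant $A'$. Multiplying by $x$ and integrating, we obtain
$$c_1u=E[xf(Y)]-\sum_{j=2}^tc_jh_j .$$
The first vector on the right has norm at most $1$, because $\Sigma_P=\mathbf I$. With $\tau=1/(tA')$, we conclude that $\operatorname{dist}(u,W)\le2/H$.

Hence, some $v$ in the net satisfies $|u-v|\le5/H$. By Chebyshev's inequality, $|(u-v)^Tx|\le(5/H)\sqrt{2/\theta}$ outside a set of mass $\theta/2$. Since $\delta_1+(5/H)\sqrt{2/\theta}\le\delta$, (3) follows.

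($\beta$) *For suitable $k$ and each $j$, we have $\operatorname{dist}(h_j,W_j)\le\tau$ with probability at least $(2d)^{-c'}$, where $c'$ is a constant.*

Write $M=M_j$, $G=G_j$, $U=u^{\otimes(j-1)}$ and $\ell=\sqrt{2\log(2d)}$. Let $e_\nu$ run through the standard basis of the tensors of order $j-1$. For a unit vector $v$, Lemma 3.1(a) gives
$$v^T\sum_\nu M(e_\nu)^2\,v=\|\kappa_{j+1}(v,\cdot)\|_F^2\le\sigma^2 .$$
For symmetric $d\times d$ matrices $B_\nu$ and independent standard normal $G_\nu$, one has $E\|\sum G_\nu B_\nu\|\le\ell\,\|\sum B_\nu^2\|^{1/2}$ [Tropp (2015), Theorem 4.1.1]. Therefore, $E\|M(G)\|\le\sigma\ell$.

Decompose $G=\zeta U+G'$, where $\zeta=\langle G,U\rangle$ is standard normal and independent of $G'$. Jensen's inequality gives $E\|M(G')\|\le\sigma\ell$. For any $N\ge1$, the event
$$\zeta\ge N\ell,\qquad\|M(G')\|\le2\sigma\ell$$
thus has probability at least $\frac12e^{-3N^2\ell^2}=\frac12(2d)^{-6N^2}$. On this event,
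$$\|M(G)/\zeta-M(U)\|\le2\sigma/N .$$

By Lemma 3.1(b), the $(k+1)$st singular value of $M(U)$ is at most $F/\sqrt k$. By Weyl's inequality, that of $M(G)/\zeta$ is at most $F/\sqrt k+2\sigma/N$. If $\Pi$ projects onto $W_j$, it follows that
$$\|(\mathbf I-\Pi)M(U)\|\le F/\sqrt k+4\sigma/N .$$
Choose the constants $k$ and $N$ so that the right side is at most $\tau$. Since $h_j=M(U)u$, claim ($\beta$) follows.

The $G_j$ are independent, so a trial succeeds with probability at least $(2d)^{-c't}$. Repeating it $\lceil(2d)^{c't}\rceil$ times proves the theorem. □

COROLLARY 3.1 (Testing anti-concentration). *Fix $\rho,\psi,\xi$ and $\theta\in(0,1)$. There are constants $\delta_1>0$, $c$ and a randomized polynomial-time test with the following properties, each holding with probability at least $1-\xi$. It accepts a sample of size $n\ge(2d)^c$ from any law in $\mathcal D(\rho,\psi)$. It rejects any data set that is not $(\delta_1,\theta)$-spread.*

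PROOF. Choose $\delta<1$ with $\psi(2\delta)\le\theta/8$, and take $t$ and $\delta_1$ from Theorem 3.1 for $(4\rho,\delta,\theta)$. Accept if the data are $(4\rho,t)$-regular and repeated searches find no slab (3). Apply Theorem 3.1 and Lemma A.3. □

**4. The algorithm.** Fix $\varepsilon\in(0,\alpha/2]$, $\rho_0\ge1$ and $\delta_0\in(0,1]$, and put
$$\Gamma=\frac{192}{(\alpha\varepsilon)^2},\qquad\rho_1=\frac{64\rho_0}{\alpha^3\delta_0^2},\qquad\delta=\frac{\delta_0}{\sqrt\Gamma}.$$
Take $t$ and $\delta_1$ from Theorem 3.1 for the parameters $(\Gamma\rho_1,\delta,\varepsilon/2)$. Our only assumption in this section is that
$$C\text{ is }(\rho_0,t)\text{-regular and }(\delta_0,\alpha\varepsilon^2/8)\text{-spread}. \tag{5}$$

The algorithm works with weights $w\in[0,1]^n$. Put
$$|w|=\frac1n\sum_iw_i,\qquad|w|_J=\frac1n\sum_{i\in J}w_i .$$
Let $P_w$ be the probability on the data proportional to $w$; the index $w$ stands for $P_w$. We call $w$ *faithful* if
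$$\#J/n-|w|_J\le\varepsilon(1-|w|).$$
The weight $(1,\dots,1)$ is faithful, and every faithful $w$ has $|w|_J\ge\alpha-\varepsilon\ge\alpha/2$.

The first lemma bounds a variance under the unknown $C$ by a computable quantity.

LEMMA 4.1. *If $w$ is faithful, then $\operatorname{Var}_Cp\le\mathcal E_{w,\rho_1}(p)$ for all $p$ of degree at most $t$.*

PROOF. Let $a=\alpha/2$, and let $Q$ be the normalized restriction of $w$ to $J$. Then $Q\le C/a$ and $Q\le P_w/a$. Put
$$e_m=E_C|\nabla^mp|^2_{\Sigma_C},\qquad e_m'=E_Q|\nabla^mp|^2_{\Sigma_C},\qquad R_m=\sum_{l\ge1}\rho_0^le_{m+l}.$$
Let $f=\nabla^mp$, taken in standard coordinates of $C$. Applying (5) to its entries gives $E_C\|f-E_Cf\|_F^2\le R_m$. The triangle inequality in $L^2(Q)$ then gives $\|E_Cf\|_F\le\sqrt{e_m'}+\sqrt{R_m/a}$. Hence, $e_m\le2e_m'+(1+2/a)R_m$ and
$$R_{m-1}=\rho_0(e_m+R_m)\le(4\rho_0/a)(e_m'+R_m).$$
Since $R_t=0$, we obtain
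$$\operatorname{Var}_Cp\le R_0\le\sum_{m\ge1}(4\rho_0/a)^me_m' .$$

Next, let $\phi$ be a linear function with standard deviation $s>0$ under $C$. By (5), the points of $J$ with $|\phi-E_w\phi|>\delta_0s$ have weight at least $\alpha/4$. Thus, $\Sigma_C\le4\Sigma_w/(\alpha\delta_0^2)$ and
$$e_m'\le\frac1a\Big(\frac4{\alpha\delta_0^2}\Big)^mE_w|\nabla^mp|^2_{\Sigma_w}.$$
The last two displays prove the claim. □

4.1. *The reduction step.* *Input*: A weight $w$ with $|w|\ge\alpha/2$ and a function $f$ with $\operatorname{Var}_wf>0$.

*Output*: Three weights $w^0,w^1,w^2\le w$.

(i) Let $q_-$ be the least $q$ for which $\{f\le q\}$ has weight at least $\alpha/8$. Let $q_+$ be the largest $q$ for which $\{f\ge q\}$ has weight at least $\alpha/8$. Weights of sets are measured as in $|w|$; note that $q_-\le q_+$.

(ii) *Partition*: put $w^1=w\,\mathbf 1\{f<q_+\}$ and $w^2=w\,\mathbf 1\{f>q_-\}$.

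(iii) *Trim*: with $r_i=(f(x_i)-q_-)^2$, put $w_i^0=w_i(1-r_i/\max_{w_l>0}r_l)$.

LEMMA 4.2. *If $w$ is faithful and $\operatorname{Var}_wf>\Gamma\operatorname{Var}_Cf$, then one of $w^0,w^1,w^2$ is faithful.*

PROOF. It suffices to find an output that loses at most $\varepsilon$ times as much weight on $J$ as it loses in total. Let $m$ and $s$ be the mean and standard deviation of $f$ under $C$, and put $R^2=32/(\alpha\varepsilon)$.

Suppose first that $q_+-q_->Rs$. By symmetry, assume $q_+-m>Rs/2$. By Chebyshev's inequality, $w^1$ loses at most $4/R^2=\varepsilon\alpha/8$ on $J$. Its total loss is at least $\alpha/8$.

Now let $q_+-q_-\le Rs$. The points of $J$ with $f\in[q_-,q_+]$ have weight at least $\alpha/4$, so $m$ is within $2s/\sqrt\alpha\le Rs/2$ of this interval. Therefore,
$$\frac1n\sum_{i\in J}w_ir_i\le s^2+(m-q_-)^2\le3R^2s^2,$$
whereas
$$\frac1n\sum_iw_ir_i\ge\frac\alpha2\operatorname{Var}_wf>\frac{3R^2s^2}\varepsilon .$$
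Hence, $w^0$ is faithful. □

4.2. *Iteration.* We grow a tree of weights from the root $(1,\dots,1)$. A node $w$ is treated as follows.

(i) If $|w|<\alpha-\varepsilon$, discard it.

(ii) Check whether the quadratic form $\operatorname{Var}_wp-\Gamma\mathcal E_{w,\rho_1}(p)$ is positive at some polynomial $p$ of degree at most $t$. If so, the children of $w$ are the outputs of the reduction step with $f=p$.

(iii) Otherwise, $P_w$ is $(\Gamma\rho_1,t)$-regular. Repeat the search of Theorem 3.1 in its standard coordinates. If a slab $|v^Tx-b|\le\delta$ of $P_w$-mass at least $\varepsilon/4$ is found, extend $v^Tx$ to an affine function $f$ on $\mathbb R^d$. The children are the outputs of the reduction step with this $f$, together with $w^3=w\,\mathbf 1\{|f-b|>\delta\}$.

(iv) If no slab is found, *accept* $w$.

Each step removes a point from the support, so a path has at most $n$ steps. A step to $w^1$, $w^2$ or $w^3$ lowers $|w|$ by at least $\alpha\varepsilon/8$. Consequently, the tree has at most $(n+1)(3n+1)^{8/(\alpha\varepsilon)}$ nodes.

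We repeat each search $O(\log n)$ times. By Theorem 3.1 and a union bound, the following then holds with probability at least $1-\xi/2$:
$$\text{every accepted }P_w\text{ is }(\Gamma\rho_1,t)\text{-regular and }(\delta_1,\varepsilon/2)\text{-spread}. \tag{6}$$

THEOREM 4.1. *Assume* (5) *and* (6). *There is a constant $K_1$, polynomial in $\rho_0$, $1/\delta_0$ and $1/\varepsilon$, such that:*

(a) *some accepted $w$ is faithful;*

(b) *if $w$ is accepted and $|w|_J\ge\varepsilon$, then $P_w$ is $K_1$-close to $C$;*

(c) *if $w,w'$ are accepted and $|\min(w,w')|\ge\varepsilon$, then $P_{w'}$ is $K_1$-close to $P_w$.*

PROOF. (a) A faithful node is not discarded. Since the tree is finite, it suffices to show that it has a faithful child unless it is accepted. In case (ii), this follows from Lemmas 4.1 and 4.2.

In case (iii), $\operatorname{Var}_wf=1$. Let $s^2=\operatorname{Var}_Cf$. If $s<\delta/\delta_0=\Gamma^{-1/2}$, Lemma 4.2 applies. Otherwise, (5) shows that the slab has $C$-mass at most $\alpha\varepsilon^2/8$. Its total weight is at least $\alpha\varepsilon/8$, so $w^3$ is faithful.

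(b) The normalized restriction $Q$ of $w$ to $J$ satisfies $Q\le P_w/\varepsilon$ and $Q\le C/\varepsilon$. By Proposition 2.1 with $\theta=\varepsilon/2$, it is close to both measures.

(c) Argue as in (b), with $Q$ proportional to $\min(w,w')$. □

PROOF OF THEOREM 2.1. Put
$$\varepsilon=\min\Big\{\frac\alpha2,\ \frac{(g+1)\alpha-1}{(g+2)^2}\Big\},\qquad\rho_0=4\rho,$$
and choose $\delta_0$ with $\psi(2\delta_0)\le\alpha\varepsilon^2/16$. These choices do not depend on $t$. By Lemma A.3, with probability at least $1-\xi/2$, (5) holds and $C$ is $2$-close to $D$.

Scan the accepted nodes. Keep $w$ if $|\min(w,w')|<\varepsilon$ for every $w'$ kept before, and return the measures $P_w$ of the kept nodes. The faithful node of Theorem 4.1(a) is either kept or overlaps a kept node by at least $\varepsilon$. By parts (b) and (c), some returned measure is $K$-close to $D$, with $K$ polynomial in $K_1$.

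For nonnegative numbers, $\sum_ly_l\le\max_ly_l+\sum_{l<l'}\min(y_l,y_{l'})$. If $g+1$ nodes were kept, we would therefore have
$$(g+1)(\alpha-\varepsilon)\le1+\binom{g+1}2\varepsilon,$$
contrary to the choice of $\varepsilon$. The running time is polynomial, since both the number of nodes and the work per node are. Finally, $g=\lfloor2/\alpha\rfloor$ gives $\varepsilon\ge\alpha^2/16$, which proves the last assertion. □

**5. Applications.** By (1), the list of Theorem 2.1 contains a good estimate of mean and covariance. It also contains the exact affine hull of $D$, which solves list-decodable subspace recovery for $\mathcal D(\rho,\psi)$. We add two further consequences.

COROLLARY 5.1 (Regression). *Let $y=\beta_0+\beta^Tx+\sigma e$, where $x$ and $e$ are independent with laws in $\mathcal D(\rho,\psi)$, $Ee=0$ and $Ee^2=1$. In the replacement model for the pairs $(x,y)$ with $n\ge(2d)^c$, one can compute in polynomial time at most $\lfloor1/\alpha\rfloor$ affine functions. With probability at least $1-\xi$, one of them satisfies*
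$$E(\hat\beta_0+\hat\beta^Tx-\beta_0-\beta^Tx)^2\le K^2\sigma^2 .$$
*In particular, recovery is exact if $\sigma=0$.*

PROOF. The pair $(x,e)$ is $\rho$-regular by Lemma A.4(a). It is spread with modulus $\psi(\sqrt2\,\delta)$, as one sees by conditioning on the summand of smaller variance. So Theorem 2.1 applies to $(x,y)$. Fit least squares under each returned measure. Under the $K$-close one, the mean squared residual of the fit is at most that of $(\beta_0,\beta)$, hence at most $K\sigma^2$. Under $D$, it is therefore at most $K^2\sigma^2$. □

COROLLARY 5.2 (Clustering with outliers). *Fix $g,\rho,\psi$ and $\pi,\varepsilon_0,\xi>0$. There are constants $c,K'$ such that the following holds. Let $D_1,\dots,D_g\in\mathcal D(\rho,\psi)$, none of them $K'$-close to another. Draw $n\ge(2d)^c$ independent observations from these laws, at least $\pi n$ from each, and let an adversary replace $\eta n\le\pi n/4$ of them. With probability at least $1-\xi$, a polynomial-time algorithm returns a partition that, up to relabeling, misclassifies at most $(\eta+\varepsilon_0)n$ of the unchanged observations.*

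PROOF. Grow the tree with $\alpha=3\pi/4$, $\varepsilon=\min\{\pi/(8g),\varepsilon_0/g^2\}$ and $\rho_0,\delta_0$ as in the proof of Theorem 2.1. Each population may be regarded as part of a clean sample of size $n$, so Theorem 4.1 applies to each of them.

Say that a node *claims* a population if it has weight at least $\varepsilon$ on the unchanged points of that population. For $K'$ large, Theorem 4.1(b) shows that an accepted node claims at most one population.

Choose accepted nodes $w^{(1)},\dots,w^{(g)}$ that maximize $|\max_lw^{(l)}|$. By Theorem 4.1(a), the maximum is at least $1-\eta-g\varepsilon$. If some population were unclaimed, it would be at most $1-3\pi/4+g\varepsilon$, which is smaller. So we may assume that $w^{(j)}$ claims exactly the $j$th population.

Assign each point to a node where its weight is largest. A misclassified point $i$ of population $j$ satisfies
$$1\le\big(1-\max_lw_i^{(l)}\big)+\sum_{l\ne j}w_i^{(l)} .$$
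Summing over $i$ bounds the fraction of such points by $\eta+g^2\varepsilon$. □

REMARKS. (a) *The exponent.* The degree $t$ comes from a compactness argument, and we give no explicit bound on $c$. The method is not meant for practical use. For statistical query algorithms, the exponent must grow as $\alpha\to0$ even in the normal model [Diakonikolas et al. (2021)].

(b) *Log-concave laws.* A universal Poincaré constant for standardized log-concave laws is the assertion of the conjecture of Kannan, Lovász and Simonovits (1995). Any such bound places all log-concave laws in one class $\mathcal D(\rho,\psi)$. We have not used it, and our results cover general log-concave laws only through it.

(c) *Certificates.* The test of Corollary 3.1 is randomized and does not produce a sum-of-squares proof. We do not decide whether such proofs of bounded degree exist for these laws.

## APPENDIX: TECHNICAL PRELIMINARIES

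LEMMA A.1. *Let $P$ be $(\rho,t)$-regular, in standard coordinates, and let $m\le t$.*

(a) *For every unit vector $u$, $E(u^Tx)^{2m}\le m!^2(3\rho)^m$.*

(b) *If $P$ has finite support, then $E\langle T,A_m(x)\rangle^2\le m!^2(2\rho)^m\|T\|_F^2$ for every tensor $T$ of order $m$.*

PROOF. (a) Put $Y=u^Tx$ and $b_m=EY^{2m}/m!^2$, so that $b_0=b_1=1$. For $m\ge2$ and $k=\lfloor m/2\rfloor$, apply regularity to $Y^m$ and use $(EY^m)^2\le EY^{2k}\,EY^{2(m-k)}$. This gives
$$b_m\le\sum_{l=1}^m\rho^lb_{m-l}+\tfrac14b_kb_{m-k},$$
and $b_m\le(3\rho)^m$ follows by induction.

(b) We may take $T$ symmetric. Put $p_T=\langle T,A_m\rangle$. For $m\ge1$, it has mean zero, and
$$\partial_{i_1}\cdots\partial_{i_l}p_T=\frac{m!}{(m-l)!}\,p_{T(i_1,\dots,i_l,\cdot)} .$$
Let $n_m$ be the maximum of $Ep_T^2/m!^2$ over $\|T\|_F=1$. Regularity gives $n_m\le\sum_{l=1}^m\rho^ln_{m-l}$. Since $n_0=1$, induction yields $n_m\le(2\rho)^m$. □

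LEMMA A.2. *Given $\rho\ge1$, $\theta\in(0,1)$ and $H>0$, there is an integer $t\ge2$ with the following property. Suppose that $EY^{2m}\le m!^2(3\rho)^m$ for $m\le t$ and that $P(|Y-b|\le\theta/(3H))\ge\theta$ for some $b$. Then some polynomial $f$ of degree at most $t$, with coefficients bounded by $t$, satisfies $Ef(Y)^2\le1$ and $Ef'(Y)\ge H$.*

PROOF. Otherwise, there is a counterexample $\nu_t$ for every $t$. The laws $\nu_t$ are tight and their centers $b$ are bounded. A subsequence converges, weakly and with all moments, to a law $\nu$. This law has an exponential moment and gives mass at least $\theta$ to a closed interval of length $2\theta/(3H)$.

Suppose that $|\int f'\,d\nu|\le H\|f\|_{L^2(\nu)}$ for all polynomials $f$. Then there is $\phi\in L^2(\nu)$ of norm at most $H$ with $\int f'\,d\nu=\int f\phi\,d\nu$ for all of them. The functions
$$is\int e^{isy}\,d\nu\qquad\text{and}\qquad\int e^{isy}\phi\,d\nu$$
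are analytic in a strip about the real axis and have the same Taylor series at $0$. Hence, they coincide, and the distributional derivative of $\nu$ is the signed measure $-\phi\nu$, of total variation at most $H$. So $\nu$ has a density bounded by $H$, and the interval has mass at most $2\theta/3$. This is a contradiction.

Thus, some polynomial satisfies $\int f^2\,d\nu<1$ and $\int f'\,d\nu>H$. It has the required properties for all large $t$ in the subsequence, contrary to the choice of $\nu_t$. □

LEMMA A.3. *Fix $\rho,\psi,\xi$, $t\ge2$ and $\delta,\theta>0$ with $\psi(2\delta)\le\theta/2$. There is a constant $c$ such that the empirical measure $C$ of $n\ge(2d)^c$ independent observations from $D\in\mathcal D(\rho,\psi)$ is, with probability at least $1-\xi$, $(4\rho,t)$-regular, $(\delta,\theta)$-spread and $2$-close to $D$.*

PROOF. Use standard coordinates of $D$. By Lemma A.1(a) and Hölder's inequality, the monomials of degree at most $2t$ have bounded variances. Given any constant $c_1$, Chebyshev's inequality allows us to choose $c$ so that, with probability at least $1-\xi/2$, their means under $C$ and $D$ differ by at most $(2d)^{-c_1}$. For $c_1$ large, $C$ is then $2$-close to $D$ and $\mathbf I/2\le\Sigma_C\le2\mathbf I$.

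Slabs form a Vapnik–Chervonenkis class of dimension $O(d)$. So, with probability at least $1-\xi/2$, their masses under $C$ and $D$ differ by at most $\theta/2$. This proves that $C$ is $(\delta,\theta)$-spread.

Now let $p$ have degree at most $t$ and $E_Dp=0$, and put $e=\mathcal E_{D,\rho}(p)$. Every partial derivative of $p$ has a $D$-mean of modulus at most $\sqrt e$. The coefficients of $p$ are recovered from these means, from the top degree downward. They are therefore bounded by $(2d)^{c_2}\sqrt e$, where $c_2$ depends only on $\rho$ and $t$. For $c_1$ large, replacing $E_D$ by $E_C$ changes each of $E_Dp^2$ and $e$ by at most $e/3$. Hence,
$$\operatorname{Var}_Cp\le\tfrac43e\le2\sum_{m\ge1}\rho^mE_C\|\nabla^mp\|_F^2\le\mathcal E_{C,4\rho}(p).\qquad\square$$

LEMMA A.4. (a) *A product of $\rho$-regular laws is $\rho$-regular.*

(b) *A standardized real random variable $Z$ with $Ee^{|Z|/b}\le2$ is $64b^2$-regular.*

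PROOF. (a) By the Efron–Stein inequality, $\operatorname{Var}p$ is at most the sum of the expected variances with respect to the single factors. Apply regularity to each factor. The derivatives that occur are distinct entries of the tensors $\nabla^mp$.

(b) For complex $|s|\le1/(2b)$, convexity gives $|Ee^{sZ}-1|\le1/2$, and the $L^2$-norm of $e^{sZ}$ is at most $\sqrt2$. Cauchy's estimate for
$$e^{sZ}/Ee^{sZ}=\sum_ms^ma_m(Z)/m!$$
bounds the $L^2$-norm of $a_m(Z)/m!$ by $\sqrt8(2b)^m$. Since $p=\sum_mE[p^{(m)}(Z)]\,a_m/m!$, the Cauchy–Schwarz inequality yields
$$\operatorname{Var}p(Z)\le8\sum_{m\ge1}(8b^2)^m\big(Ep^{(m)}(Z)\big)^2\le\sum_{m\ge1}(64b^2)^mEp^{(m)}(Z)^2 .\qquad\square$$
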